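\documentclass[a4paper, bibliography=totoc]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\tdim}{tdim}
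\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\diam}{diam}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\skp}[1]{\langle#1\rangle}
\newcommand{\set}[1]{\left\{#1\right\}}

\title{A sharp converse to Rademacher's Theorem in every target dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a null $G_{\delta\sigma}$ set $E\subseteq\R^{d}$ and $l<d$, we construct a Lipschitz mapping $\R^{d}\to\R^{l}$ which is differentiable everywhere outside $E$ and whose points of differentiability in $E$ admit a tangent field of dimension $d-l-1$. This dimension is optimal. In particular, up to purely unrectifiable sets, the non-differentiability sets of real valued Lipschitz functions on the plane are exactly the null $G_{\delta\sigma}$ sets.
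\end{abstract}

\section{Introduction.}
By a theorem of Zahorski~\cite{Z}, a subset of $\R$ is the set of non-differentiability points of a Lipschitz function if and only if it is Lebesgue null and $G_{\delta\sigma}$. Both conditions remain necessary for Lipschitz mappings $\R^{d}\to\R^{l}$. When $l<d$ they are not sufficient, since there are null sets in which every such mapping has a point of differentiability. In this paper we determine by how much Zahorski's theorem fails. It holds up to an error set whose dimension, measured by the tangent directions of curves, is $d-l-1$, and this number cannot be lowered.

The first null set containing a point of differentiability of every Lipschitz function $\R^{2}\to\R$ was found by Preiss~\cite{P}. Such \emph{universal differentiability sets} may be compact and of Minkowski dimension one~\cite{DoM,DyM}. Preiss and Speight~\cite{PS} constructed null sets with the corresponding property for mappings $\R^{d}\to\R^{d-1}$. For $l\geq d$, on the other hand, every null set lies in a non-differentiability set, according to results announced by Alberti, Cs\"ornyei and Preiss~\cite{ACP1,ACP2} and by Cs\"ornyei and Jones~\cite{CJ}.

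Much less is known about what a mapping with $l<d$ can achieve on a given null set. By work of Alberti and Marchese~\cite{AM} and of De~Philippis and Rindler~\cite{DPR}, each singular measure admits a real valued Lipschitz function which is non-differentiable almost everywhere, but the function depends on the measure. Maleva and Preiss~\cite{MP} ask for a geometric description of the non-differentiability sets of real valued functions. They give a sufficient condition, cone unrectifiability, and they realise countable unions of cone unrectifiable $F_{\sigma}$ sets as exact non-differentiability sets. Closest to the present work is an example of Cs\"ornyei, Preiss and Ti\v{s}er~\cite{CPT}. They build a planar universal differentiability set from rapidly thinning strips, together with a Lipschitz function whose differentiability points in it form a purely unrectifiable set. Dymond~\cite{Dy} simplified this example, extended it to directional derivatives outside a thin cone, and applied it to typical differentiability.

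We show that every null set in the plane behaves like this example, and we find the right form of the phenomenon in all dimensions. To state it, we use the weak tangent fields of~\cite{ACP1}.

\begin{definition}
A \emph{tangent field} of a Borel set $E\subseteq\R^{d}$ is a Borel mapping $\tau$ from $E$ to the linear subspaces of $\R^{d}$ such that every $\C^{1}$ curve $\gamma$ satisfies
\[
\gamma'(t)\in\tau(\gamma(t))\qquad\text{for almost every }t\in\gamma^{-1}(E).
\]
We write $\tdim E$ for the least $k$ such that $E$ has a tangent field with $\dim\tau\leq k$ everywhere, and we set $\tdim\emptyset=-1$.
\end{definition}

Thus $\tdim E\leq0$ means that $E$ is purely unrectifiable. If $\tdim E\leq k$, then Fubini's Theorem shows that $E$ meets every $(k+1)$-dimensional $\C^{1}$ surface in a set of surface measure zero. Let $\Diff(f)$ denote the Borel set of points at which $f$ is differentiable.

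\begin{theorem}\label{thm:main}
Let $1\leq l\leq d$ and let $E\subseteq\R^{d}$ be a Lebesgue null $G_{\delta\sigma}$ set. Then there are a Lipschitz mapping $f\colon\R^{d}\to\R^{l}$ and a Borel set $P\subseteq E$ with $\tdim P\leq d-l-1$ such that:
\begin{enumerate}[(a)]
\item $f$ is differentiable at every point of $\R^{d}\setminus E$.
\item $f$ is differentiable at no point of $E\setminus P$. Moreover, at each such point the directions in which $f$ has a one-sided directional derivative lie in a proper subspace of $\R^{d}$.
\end{enumerate}
\end{theorem}

Since every null set is contained in a null $G_{\delta}$ set, the case $d=2$, $l=1$ gives the following.

\begin{corollary}
For every null set $E\subseteq\R^{2}$ there is a Lipschitz function $f\colon\R^{2}\to\R$ such that $E\cap\Diff(f)$ is contained in a purely unrectifiable Borel set. If $E$ is $G_{\delta\sigma}$, then $f$ may be taken differentiable at every point outside $E$.
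\end{corollary}

In any dimension we obtain one real valued function whose non-differentiability set agrees with $E$ almost everywhere on all $\C^{1}$ hypersurfaces at once. For $l=d$ the set $P$ is empty and we recover the announced converse to Rademacher's Theorem. Our concern is the range $l<d$, where the error set is unavoidable and the bound on it is exact.

\begin{theorem}\label{thm:sharp}
For each $d\geq2$ there is a null $G_{\delta}$ set $E\subseteq\R^{d}$ such that
\[
\tdim(E\cap\Diff(f))\geq d-l-1
\]
for every $1\leq l<d$ and every Lipschitz mapping $f\colon\R^{d}\to\R^{l}$.
\end{theorem}

The set here is that of Preiss and Speight. The lower bound comes from a general principle: on any Borel set with a tangent field of dimension less than $d$, each coordinate of a suitable Lipschitz mapping removes one tangent direction.

\begin{theorem}\label{thm:drop}
Let $0\leq k<d$ and $1\leq l\leq k+1$, and let $E\subseteq\R^{d}$ be a Borel set with $\tdim E\leq k$. Then there is a Lipschitz mapping $f\colon\R^{d}\to\R^{l}$ with
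\[
\tdim(E\cap\Diff(f))\leq k-l.
\]
\end{theorem}

The endpoint $l=k+1$, in which no point of differentiability survives, belongs to the programme announced in~\cite{ACP2}.

Our construction takes two ideas from \cite{CPT} and \cite{Dy}. The amplitude of the perturbations making up $f$ is reduced wherever the construction runs into difficulty, and martingales along curves control the set where the amplitude tends to zero. In those papers the martingale estimates come from the convex geometry of strips. A general null set has no such geometry, and we use positivity in its place. Our perturbations are built from uniformly small mappings whose derivatives near $E$ are close to positive semidefinite matrices $Q_{j}$. The inequality $\abs{Q_{j}v}^{2}\leq\skp{Q_{j}v,v}$ then gives a square summability estimate along every curve. The second new ingredient is a bounded recursion for $l\times d$ matrices, driven by the $Q_{j}$, which can stall only if a certain common kernel has dimension at most $k-l$. We reduce the amplitude when it stalls. Kronecker's Lemma shows that, where the amplitude tends to zero, the tangents of curves lie asymptotically in that kernel.

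Section~\ref{sec:con} carries this out, and Section~\ref{sec:thin} supplies the small mappings. Two of the auxiliary statements used there are due to others. Lemma~\ref{lemma:convex} is a form of a recent estimate of G\'asp\'ar~\cite{G}, and Lemma~\ref{lemma:hull} is a form of a result announced by M\'ath\'e (see~\cite[Section~1]{MP}). We prove both in the Appendix, so that nothing rests on unpublished work.

\section{Preliminaries and Notation.}
We write $\abs{\cdot}$ for the Euclidean norm of a vector or a matrix, $\norm{\cdot}$ for the operator norm, $\leb$ for Lebesgue measure and $\pi_{V}$ for the orthogonal projection onto a subspace $V$. For a compact, convex set $\K$ of matrices, $[\K]_{\eps}$ is its closed $\eps$-neighbourhood with respect to $\abs{\cdot}$. The property `$Dh\in\K$ almost everywhere' of a Lipschitz mapping $h$ passes to mollifications and to uniform limits.

A $\C^{1}$ curve is a $\C^{1}$ mapping from a compact interval to $\R^{d}$ with unit speed. A Lipschitz curve agrees with a $\C^{1}$ mapping outside a set of arbitrarily small measure. Hence our almost everywhere conditions on $\C^{1}$ curves extend to Lipschitz curves parametrised by arc length.

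All partitions of unity are smooth, locally finite and indexed by positive integers, and their members have compact support.

\begin{lemma}\label{lemma:glue}
Let $\Omega\subseteq\R^{d}$ be open and convex, $(\varphi_{i})$ be a partition of unity on an open set $U\subseteq\Omega$, and $\K,\M$ be compact, convex sets of $m\times d$ matrices. Let $h_{0}$ be defined on $\Omega$ and $h_{i}$ on a neighbourhood of $\spt\varphi_{i}$. Suppose that these mappings are Lipschitz, that their derivatives lie in $\M$ almost everywhere, and that
\[
\abs{h_{i}-h_{0}}(1+\abs{D\varphi_{i}})\leq2^{-i}\eta\qquad\text{on }\spt\varphi_{i}.
\]
Then $h:=h_{0}+\sum_{i}\varphi_{i}(h_{i}-h_{0})$ is Lipschitz, $\abs{h-h_{0}}\leq\eta$ and $Dh\in[\M]_{\eta}$ a.e. If $x\in U$, and $Dh_{i}\in\K$ a.e.\ near $x$ whenever $x\in\spt\varphi_{i}$, then $Dh\in[\K]_{\eta}$ a.e.\ near $x$.
\end{lemma}
\begin{proof}
The partial sums converge uniformly. The derivative of the $n$-th one is within $\eta$ of the convex combination $(1-\sum_{i\leq n}\varphi_{i})Dh_{0}+\sum_{i\leq n}\varphi_{i}Dh_{i}$. For the last assertion, note that a small neighbourhood of $x$ meets only those finitely many supports which contain $x$.
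\end{proof}

Fix $c:=1/(2d+4)$. Let $\Sy$ be the set of symmetric $d\times d$ matrices $Q$ with $0\leq Q\leq\Id$, and for $0\leq k<d$ let
\[
\Q_{k}:=\set{Q\in\Sy\colon\tr(Q\pi_{V})\geq c\text{ for every subspace $V$ of dimension }k+1}.
\]
This set is compact and convex, and its elements have kernels of dimension at most $k$. It contains every orthogonal projection of rank at least $d-k$, because the range of such a projection meets each $V$ above non-trivially. Note that $\Q_{d-1}=\set{Q\in\Sy\colon\tr Q\geq c}$.

\begin{definition}\label{def:thin}
A set $E\subseteq\R^{d}$ is \emph{$k$-thin} if for every open ball $\Omega$ and every $\eps>0$ there is a Lipschitz mapping $h\colon\Omega\to\R^{d}$ such that $\abs{h}\leq\eps$, $Dh\in[\Sy]_{\eps}$ a.e.\ in $\Omega$, and $Dh\in[\Q_{k}]_{\eps}$ a.e.\ in some open set containing $E\cap\Omega$. It is \emph{differentiably $k$-thin} if $h$ can also be chosen differentiable at every point of $\Omega$.
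\end{definition}

\begin{lemma}\label{lemma:local}
Let $E$ be $k$-thin, $U\supseteq E$ be open, $\omega\colon U\to(0,\infty)$ be continuous and $\eps\in(0,1)$. Then there are a $2$-Lipschitz mapping $g\colon\R^{d}\to\R^{d}$ and an open set $W$ with $E\subseteq W\subseteq U$ such that $g=0$ outside $U$, $\abs{g}\leq\omega$ on $U$, and $g$ is smooth on $W$ with $Dg\in[\Q_{k}]_{\eps}$ there. If $E$ is differentiably $k$-thin, then $g$ may be taken differentiable at every point of $U$.
\end{lemma}
\begin{proof}
Take a partition of unity $(\varphi_{i})$ on $U$. Apply Definition~\ref{def:thin} on a ball containing $\spt\varphi_{i}$, with a parameter at most $\eps/4$ and so small that the resulting mapping $h_{i}$ satisfies $\abs{h_{i}}\leq\omega/2$ and $\abs{h_{i}}(1+\abs{D\varphi_{i}})\leq2^{-i}\eps/4$ on $\spt\varphi_{i}$. By Lemma~\ref{lemma:glue} with $h_{0}=0$, the mapping $h:=\sum_{i}\varphi_{i}h_{i}$ has $Dh\in[\Sy]_{\eps/2}$ a.e.\ in $\R^{d}$, and $Dh\in[\Q_{k}]_{\eps/2}$ a.e.\ in an open set $W$ with $E\subseteq W\subseteq U$.

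Next take a partition of unity $(\psi_{i})$ on $W$. Let $\widetilde h_{i}$ be a mollification of $h$ at a scale less than $\dist(\spt\psi_{i},\R^{d}\setminus W)$ and so small that
\[
|\widetilde h_{i}-h|(1+\abs{D\psi_{i}})\leq2^{-i}\min\set{\eps/2,\ \omega/2,\ \dist(\cdot,\R^{d}\setminus W)^{2}}\qquad\text{on }\spt\psi_{i}.
\]
By Lemma~\ref{lemma:glue}, $g:=h+\sum_{i}\psi_{i}(\widetilde h_{i}-h)$ has the required properties. If all $h_{i}$ are differentiable, then $h$ is differentiable on $U$. So is $g$, because $g-h$ has derivative zero at each point outside $W$.
\end{proof}

\section{Construction of a Lipschitz Mapping.}\label{sec:con}
This section proves the following statement, on which all three theorems rest.

\begin{proposition}\label{prop:main}
Let $0\leq k<d$ and $1\leq l\leq k+1$, and let $E\subseteq\R^{d}$ be $k$-thin. Then there are a $14$-Lipschitz mapping $f\colon\R^{d}\to\R^{l}$ with $\abs{f}\leq3$ and a $G_{\delta}$ set $H$ with $\tdim H\leq k-l$ such that, at each point of $E\setminus H$, the directions in which $f$ has a one-sided directional derivative lie in a proper subspace.

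If $E$ is $G_{\delta}$ and differentiably $k$-thin, we may also arrange that $H\subseteq E$ and that $f$ is differentiable at every point outside $E$.
\end{proposition}

\subsection{A recursion for matrices.}
Let $\X$ be the set of $l\times d$ matrices of operator norm at most one. Let $A_{1},\ldots,A_{N}\in\X$ list the $l\times d$ matrices with all entries in $\set{0,1/d}$, and extend the list by $A_{j+N}=A_{j}$. Put
\[
\Phi_{j}(X):=(\Id-XX^{T})A_{j}-X,\qquad X\in\X.
\]
In the operator norm, $\Phi_{j}$ is bounded by $2$ and is $3$-Lipschitz.

\begin{lemma}\label{lemma:matrix}
\begin{enumerate}[(a)]
\item\label{m:a} If $X\in\X$ and $Q\in\Sy$, then $X+\Phi_{j}(X)Q\in\X$.
\item\label{m:b} There is $\kappa>0$ with the following property. Let $X_{0}\in\X$ and $Q_{1},\ldots,Q_{N}\in\Q_{k}$ satisfy
\[
\dim(\ker X_{0}\cap\ker Q_{1}\cap\dots\cap\ker Q_{N})>k-l,
\]
and let $X_{i}:=X_{i-1}+\Phi_{i}(X_{i-1})Q_{i}$. Then $\max_{1\leq i\leq N}\norm{X_{i}-X_{i-1}}\geq2\kappa$.
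\end{enumerate}
\end{lemma}
\begin{proof}
Write $R=\Id-XX^{T}$, so that $0\leq R\leq\Id$. The transpose of the matrix in \eqref{m:a} sends $u\in\R^{l}$ to $(\Id-Q)y+Qz$, where $y=X^{T}u$ and $z=A_{j}^{T}Ru$. In an orthonormal eigenbasis of $Q$, each coordinate of this vector is a convex combination of the corresponding coordinates of $y$ and $z$. Its squared norm is therefore at most
\[
\abs{y}^{2}+\abs{z}^{2}\leq\skp{XX^{T}u,u}+\skp{Ru,u}=\abs{u}^{2}.
\]

The tuples considered in \eqref{m:b} form a compact set, so it suffices to rule out that all $X_{i}$ equal one matrix $X$. Suppose that they do. Choose a subspace $V$ of the common kernel with $\dim V=k-l+1$. Then $\dim V^{\perp}\geq l$. For an arbitrary $l\times d$ matrix $A$ consider
\[
L_{A}:=A^{T}R-X^{T}\colon\R^{l}\to\R^{d}.
\]
On $\ker R$ this mapping equals $-X^{T}$, which is isometric there and takes values in $V^{\perp}$. On $(\ker R)^{\perp}$ it can be made any linear mapping by the choice of $A$. Hence $\pi_{V^{\perp}}L_{A}$ is injective for some $A$, and some $l\times l$ minor of $\pi_{V^{\perp}}L_{A}$ is a non-zero polynomial in the entries of $A$. Changing one entry adds a multiple of a fixed matrix of rank at most one, so this polynomial has degree at most one in each entry. It therefore cannot vanish at all of $A_{1},\ldots,A_{N}$.

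Thus, for some $i$, the range of $L_{A_{i}}=\Phi_{i}(X)^{T}$ has dimension $l$ and meets $V$ trivially. Since $\Phi_{i}(X)Q_{i}=0$ and $Q_{i}$ is symmetric, this range lies in $\ker Q_{i}$. So does $V$. We get $\dim\ker Q_{i}\geq k+1$, contrary to $Q_{i}\in\Q_{k}$.
\end{proof}

\subsection{The mapping $f$.}
Let $\eps_{j}=2^{-j}$. Fix open sets $G_{j}\supseteq E$, chosen with intersection $E$ if $E$ is $G_{\delta}$. We construct the following objects:
\begin{itemize}
\item decreasing open sets $U_{j}\supseteq E$;
\item mappings $f_{j}\colon\R^{d}\to\R^{l}$ which are smooth on $U_{j}$;
\item continuous mappings $X_{j}\colon U_{j}\to\X$ and amplitudes $a_{j}\colon U_{j}\to(0,1]$;
\item $\frac12$-Lipschitz scales $r_{j}\colon\R^{d}\to[0,\eps_{j}]$ which are positive exactly on $U_{j}$.
\end{itemize}
We start from $U_{0}=\R^{d}$, $f_{0}=0$, $X_{0}=0$ and $a_{0}=r_{0}=1$.

\paragraph{Definition of $f_{j}$ and $U_{j}$.}
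Let $j\geq1$. Choose a smooth matrix field $S_{j}$ on $U_{j-1}$ with $\norm{S_{j}-a_{j-1}\Phi_{j}(X_{j-1})}\leq\eps_{j}$. In particular $\norm{S_{j}}\leq3$. Apply Lemma~\ref{lemma:local} with $U=U_{j-1}$ and $\eps=\eps_{j}$, in its differentiable form if available, to obtain $g_{j}$ and $W_{j}$ with
\begin{equation}\label{eq:g}
\abs{g_{j}}\leq\frac{\eps_{j}r_{j-1}^{2}}{1+\abs{DS_{j}}}\qquad\text{on }U_{j-1}.
\end{equation}
Let $u_{j}=S_{j}g_{j}$ on $U_{j-1}$ and $u_{j}=0$ elsewhere. Put $f_{j}=f_{j-1}+u_{j}$ and $U_{j}=W_{j}\cap G_{j}$.

\paragraph{Definition of $X_{j}$ and $a_{j}$.}
For $x\in U_{j}$ let $Q_{j}(x)$ be the point of $\Q_{k}$ nearest to $Dg_{j}(x)$. Then $Q_{j}$ is continuous and $\norm{Dg_{j}-Q_{j}}\leq\eps_{j}$. On $U_{j}$ define
\begin{gather*}
\Delta_{j}=\Phi_{j}(X_{j-1})Q_{j},\qquad\widetilde X_{j}=X_{j-1}+\Delta_{j},\\
\rho_{j}=\begin{cases}
\frac12\bigl(1-\kappa^{-1}\max_{j-N<i\leq j}\norm{\Delta_{i}}\bigr)^{+}&\text{if $N$ divides $j$,}\\
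0&\text{otherwise,}
\end{cases}\\
X_{j}=(1-\rho_{j})\widetilde X_{j},\qquad a_{j}=(1-\rho_{j})a_{j-1}.
\end{gather*}
Both $\widetilde X_{j}$ and $X_{j}$ take values in $\X$, by Lemma~\ref{lemma:matrix}~\eqref{m:a}.

\paragraph{Definition of $r_{j}$.}
Let $s_{j}(x)$ be the supremum of those $s\in[0,1]$ for which the open ball $B(x,s)$ lies in $U_{j}$ and each of $Df_{j}$, $Dg_{j}$ and $X_{j}$ oscillates on it by at most $\eps_{j}$ in the operator norm. The function $s_{j}$ is $1$-Lipschitz and is positive exactly on $U_{j}$. We put $r_{j}=\frac12\min\set{r_{j-1},s_{j}}$, which completes the induction.

\medskip
By \eqref{eq:g} we have $\abs{u_{j}}\leq3\eps_{j}r_{j-1}^{2}$ on $\R^{d}$. Hence the $f_{j}$ converge uniformly to a mapping $f$ with
\begin{equation}\label{eq:tail}
\abs{f-f_{j}}\leq3\eps_{j}r_{j}^{2},\qquad j\geq0.
\end{equation}
In particular $\abs{f}\leq3$. We define
\[
\widetilde E:=\bigcap_{j}U_{j}\supseteq E,\qquad H:=\set{x\in\widetilde E\colon a_{j}(x)\to0}.
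\]
Both sets are $G_{\delta}$, since the $a_{j}$ are continuous and decrease with $j$. If $E$ is $G_{\delta}$, then $\widetilde E=E$.

\begin{lemma}\label{lemma:lip}
The mapping $f$ is $14$-Lipschitz. If $E$ is differentiably $k$-thin, then $f$ is differentiable at every point outside $\widetilde E$.
\end{lemma}
\begin{proof}
The bound $\abs{u_{j}}\leq3\eps_{j}r_{j-1}^{2}$ shows that $u_{j}$ has derivative zero at every point outside $U_{j-1}$. In $U_{j-1}$ it is locally Lipschitz, with $\norm{Du_{j}}\leq6+\eps_{j}$ a.e. Thus $u_{j}$ is $7$-Lipschitz. The product rule and \eqref{eq:g} also give
\begin{equation}\label{eq:Du}
\norm{Du_{j}-a_{j-1}\Delta_{j}}\leq5\eps_{j}\qquad\text{on }U_{j}.
\end{equation}
On $U_{j}$ we have
\[
\sum_{i=1}^{j}a_{i-1}\Delta_{i}=a_{j}X_{j}+\sum_{i=1}^{j}(a_{i-1}\widetilde X_{i}-a_{i}X_{i}).
\]
The $i$-th term of the last sum equals $a_{i-1}(1-(1-\rho_{i})^{2})\widetilde X_{i}$, and so has norm at most $2(a_{i-1}-a_{i})$. The whole expression therefore has norm at most $2$, and $\norm{Df_{j}}\leq7$ on $U_{j}$. Almost everywhere in $U_{m}\setminus U_{m+1}$, where $m<j$, we have $Df_{j}=Df_{m}+Du_{m+1}$. It follows that every $f_{j}$, and hence $f$, is $14$-Lipschitz.

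In the differentiable case each $u_{j}$ is differentiable on all of $\R^{d}$. If $x\notin U_{j}$, then $r_{j}(x)=0$, and \eqref{eq:tail} shows that $f-f_{j}$ has derivative zero at $x$.
\end{proof}

\begin{lemma}\label{lemma:nondiff}
Let $x\in\widetilde E\setminus H$. Then $\set{v\colon\Delta_{j}(x)v\to0}$ is a proper subspace of $\R^{d}$. It contains every direction in which $f$ has a one-sided directional derivative at $x$.
\end{lemma}
\begin{proof}
Since $\lim a_{j}(x)>0$, we have $\rho_{j}(x)\to0$. Hence $\limsup\norm{\Delta_{j}(x)}\geq\kappa$, and the subspace is proper. Let $\abs{v}=1$ and $t_{j}=r_{j}(x)$. We have $r_{j}(x+t_{j}v)\leq\frac32t_{j}$, so the choice of $r_{j}$ and \eqref{eq:tail} give
\[
\abs{\frac{f(x+t_{j}v)-f(x)}{t_{j}}-Df_{j}(x)v}\leq11\eps_{j}.
\]
If the one-sided derivative in direction $v$ exists, then $Df_{j}(x)v$ converges. By \eqref{eq:Du}, this implies $a_{j-1}(x)\Delta_{j}(x)v\to0$, and so $\Delta_{j}(x)v\to0$.
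\end{proof}

\subsection{Martingales along $\C^{1}$ curves.}
Fix a $\C^{1}$ curve $\gamma$. After cutting it into pieces and reparametrising, we may assume that it is defined on $[0,1]$ and has constant speed at most one. In this subsection $Q_{j}$, $X_{j}$, $\widetilde X_{j}$ and $a_{j}$ are evaluated at $\gamma(t)$.

Let $I_{j}=\gamma^{-1}(U_{j})\cap[0,1)$. Let $\D_{j}$ be the family of maximal half-open dyadic intervals $J\subseteq[0,1)$ with $\leb(J)\leq\inf_{J}r_{j}\circ\gamma$. These intervals partition $I_{j}$, and for $j\geq1$ each lies in a member of $\D_{j-1}$. Moreover,
\begin{equation}\label{eq:scale}
\leb(J)\leq r_{j}(\gamma(t))\leq3\leb(J)\qquad\text{for }J\in\D_{j},\ t\in\overline J.
\end{equation}
Indeed, the upper bound is trivial if $J=[0,1)$. Otherwise the parent of $J$ contains a point at which the $\frac12$-Lipschitz function $r_{j}\circ\gamma$ is less than $2\leb(J)$.

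Let $\Sigma_{j}$ be the $\sigma$-algebra on $[0,1)$ generated by $\D_{j}$ and the Borel subsets of $[0,1)\setminus I_{j}$. These $\sigma$-algebras increase with $j$. We write $\Exp_{j}$ for the conditional expectation with respect to $\Sigma_{j}$. It averages over each member of $\D_{j}$ and acts as the identity outside $I_{j}$. Put
\[
\beta_{j}:=\Exp_{j}[\gamma'],\qquad Y_{j}:=\Exp_{j}[(g_{j}\circ\gamma)'].
\]
Then $\beta_{j}\to\gamma'$ uniformly. Martingale differences are orthogonal, so
\begin{equation}\label{eq:beta}
\sum_{j\geq1}\int_{0}^{1}\abs{\beta_{j}-\beta_{j-1}}^{2}\leq1.
\end{equation}
We have $\abs{Y_{j}}\leq2$. Outside $I_{j-1}$ the mapping $g_{j}\circ\gamma$ vanishes, and so $Y_{j}=0$ a.e.\ there. By \eqref{eq:g} and \eqref{eq:scale}, the increment of $g_{j}\circ\gamma$ over an interval $J\in\D_{j-1}$ has norm at most $6\eps_{j}\leb(J)$. On an interval of $\D_{j}$, the matrix $Dg_{j}\circ\gamma$ oscillates by at most $\eps_{j}$. Hence
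\begin{equation}\label{eq:Y}
\abs{\Exp_{j-1}Y_{j}}\leq6\eps_{j}\quad\text{a.e.},\qquad\qquad\abs{Y_{j}-Q_{j}\beta_{j}}\leq2\eps_{j}\quad\text{on }I_{j}.
\end{equation}
The next lemma is where the positivity of $Q_{j}$ replaces the geometry of strips.

\begin{lemma}\label{lemma:energy}
We have $\sum_{j}\int_{0}^{1}\abs{Y_{j}}^{2}<\infty$. Consequently $Q_{j}\gamma'\to0$ a.e.\ in $\gamma^{-1}(\widetilde E)$.
\end{lemma}
\begin{proof}
Since $0\leq Q_{j}\leq\Id$, we have $\abs{Q_{j}\beta_{j}}^{2}\leq\skp{Q_{j}\beta_{j},\beta_{j}}$. By \eqref{eq:Y}, the quantity $\abs{Y_{j}}^{2}-\skp{Y_{j},\beta_{j}}$ is therefore at most $8\eps_{j}$ on $I_{j}$. It is at most $6$ on $I_{j-1}\setminus I_{j}$, and it vanishes a.e.\ elsewhere. Furthermore,
\begin{align*}
\int\skp{Y_{j},\beta_{j}}&=\int\skp{Y_{j},\beta_{j}-\beta_{j-1}}+\int\skp{\Exp_{j-1}Y_{j},\beta_{j-1}}\\
&\leq\frac12\int\abs{Y_{j}}^{2}+\frac12\int\abs{\beta_{j}-\beta_{j-1}}^{2}+6\eps_{j}.
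\end{align*}
Together these estimates give
\[
\frac12\int\abs{Y_{j}}^{2}\leq\frac12\int\abs{\beta_{j}-\beta_{j-1}}^{2}+14\eps_{j}+6\leb(I_{j-1}\setminus I_{j}).
\]
The right hand side is summable, by \eqref{eq:beta} and because the sets $I_{j-1}\setminus I_{j}$ are disjoint. Thus $Y_{j}\to0$ a.e., and the second assertion follows from \eqref{eq:Y}.
\end{proof}

\begin{lemma}\label{lemma:kronecker}
We have $X_{j}\gamma'\to0$ a.e.\ in $\gamma^{-1}(H)$.
\end{lemma}
\begin{proof}
On $I_{j}$ let
\[
\xi_{j}:=\widetilde X_{j}\beta_{j}-X_{j-1}\beta_{j-1}=X_{j-1}(\beta_{j}-\beta_{j-1})+\Phi_{j}(X_{j-1})Q_{j}\beta_{j}.
\]
On each interval of $\D_{j-1}$ let $\widehat X_{j-1}$ be the value of $X_{j-1}$ at the left endpoint, and let $\widehat X_{j-1}=0$ outside $I_{j-1}$. This function is $\Sigma_{j-1}$-measurable, so
\[
\widehat\xi_{j}:=\widehat X_{j-1}(\beta_{j}-\beta_{j-1})+\Phi_{j}(\widehat X_{j-1})(Y_{j}-\Exp_{j-1}Y_{j})
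\]
is a martingale difference sequence. By \eqref{eq:beta} and Lemma~\ref{lemma:energy} we have $\sum_{j}\int|\widehat\xi_{j}|^{2}<\infty$. A martingale bounded in $L^{2}$ converges almost everywhere~\cite[Chapter~12]{W}, and hence so does $\sum_{j}\widehat\xi_{j}$. On $I_{j}$ we have $\|\widehat X_{j-1}-X_{j-1}\|\leq\eps_{j-1}$. With \eqref{eq:Y}, this bounds $|\xi_{j}-\widehat\xi_{j}|$ there by an absolute constant times $\eps_{j}$. Therefore $\sum_{j}\xi_{j}$ converges a.e.\ in $\gamma^{-1}(\widetilde E)$.

Since $X_{j}/a_{j}=\widetilde X_{j}/a_{j-1}$, we have
\[
\frac{X_{j}\beta_{j}}{a_{j}}=\frac{X_{j-1}\beta_{j-1}}{a_{j-1}}+\frac{\xi_{j}}{a_{j-1}},
\qquad\text{and so}\qquad
X_{j}\beta_{j}=a_{j}\sum_{i=1}^{j}\frac{\xi_{i}}{a_{i-1}}.
\]
Kronecker's Lemma~\cite[Chapter~12]{W} states that $b_{j}^{-1}\sum_{i\leq j}b_{i}\xi_{i}\to0$ whenever $\sum_{i}\xi_{i}$ converges and the positive numbers $b_{i}$ increase to infinity. On $\gamma^{-1}(H)$ it applies with $b_{i}=1/a_{i-1}$. As $a_{j}\leq b_{j}^{-1}$, we get $X_{j}\beta_{j}\to0$ a.e.\ there. It remains to recall that $\beta_{j}\to\gamma'$.
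\end{proof}

\subsection{A tangent field of $H$.}
\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemmas~\ref{lemma:lip} and~\ref{lemma:nondiff}, we only have to show that $\tdim H\leq k-l$. For $x\in H$ let
\[
\tau(x):=\set{v\in\R^{d}\colon Q_{j}(x)v\to0\text{ and }X_{j}(x)v\to0}.
\]
This is the kernel of the seminorm $v\mapsto\limsup_{j}(\abs{Q_{j}(x)v}+\abs{X_{j}(x)v})$, which is Borel in $x$ and $2$-Lipschitz in $v$. Hence $\set{x\colon\tau(x)\cap F\neq\emptyset}$ is Borel for every compact $F$, and $\tau$ is a Borel mapping. By Lemmas~\ref{lemma:energy} and~\ref{lemma:kronecker}, it is a tangent field of $H$.

Let $x\in H$. Then $\rho_{j}(x)>0$ for infinitely many multiples $j$ of $N$, and for these $j$ we have $\max_{j-N<i\leq j}\norm{\Delta_{i}(x)}<\kappa$. Along a subsequence, the tuples
\[
(X_{j-N}(x),Q_{j-N+1}(x),\ldots,Q_{j}(x))
\]
converge in $\X\times\Q_{k}^{N}$. Each entry of the limit tuple vanishes on $\tau(x)$. Since $\rho_{i}=0$ for $j-N<i<j$, the matrices $\Delta_{i}(x)$ with $j-N<i\leq j$ are the steps of the recursion of Lemma~\ref{lemma:matrix}~\eqref{m:b} for the displayed tuple. By continuity, all steps for the limit tuple have norm at most $\kappa$. That lemma now gives $\dim\tau(x)\leq k-l$. When $l=k+1$ this is impossible, so $H$ is empty, as required.
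\end{proof}

\section{Thin Sets.}\label{sec:thin}
\subsection{Null sets.}
We begin with a version of G\'asp\'ar's estimate~\cite[Proposition~3.1]{G}. A direct variational proof is given in Appendix~\ref{app:convex}.

\begin{lemma}\label{lemma:convex}
Let $K\subseteq\R^{d}$ be compact with $\leb(K)<\leb(B(0,r))$. Then there is a smooth mapping $h\colon\R^{d}\to\R^{d}$ with Lipschitz derivative such that $\abs{h}\leq r$ and $Dh\in\Sy$ everywhere, and $\tr Dh\geq1$ on $K$.
\end{lemma}

We will add infinitely many such mappings, and the sum has to be differentiable at every point. For this we need the trace of $Dh(x)$ to control
\[
L_{h}(x):=\sup_{y\neq x}\frac{\abs{h(y)-h(x)}}{\abs{y-x}}.
\]
We achieve this by averaging over a nested family of sets, a device also used in~\cite[Section~2]{MP}.

\begin{lemma}\label{lemma:max}
Let $\Omega$ be an open ball and $\eta\in(0,1)$. There is $\delta(\eta)>0$, depending also on $\Omega$, with the following property. Every compact $K\subseteq\overline\Omega$ with $\leb(K)<\delta(\eta)$ admits a smooth mapping $h\colon\R^{d}\to\R^{d}$ with $\abs{h}\leq\eta$ and $Dh\in\Sy$ everywhere, $\tr Dh\geq1$ on $K$, and
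\[
L_{h}\leq\tr Dh+\eta\qquad\text{on }\Omega.
\]
\end{lemma}
\begin{proof}
First, there is $M=M(\Omega,\eta)$ such that every smooth $h$ with $Dh\in\Sy$ and $\abs{h}\leq s\leq\eta/8$ satisfies
\begin{equation}\label{eq:weak}
\leb\bigl(\set{x\in\overline\Omega\colon L_{h}(x)\geq\eta/2}\bigr)\leq Ms.
\end{equation}
To see this, let $\Omega'$ be the $2$-neighbourhood of $\Omega$. Since $\norm{Dh}^{2d}\leq\tr Dh=\dv h$, the Divergence Theorem bounds $\int_{\Omega'}\norm{Dh}^{2d}$ by a constant times $s$. Difference quotients with $\abs{y-x}\geq1$ are at most $\eta/4$. By Morrey's inequality, the $2d$-th power of any other difference quotient is at most a constant times the mean of $\norm{Dh}^{2d}$ over $B(x,2\abs{y-x})\subseteq\Omega'$. So \eqref{eq:weak} follows from the weak type estimate for the Hardy--Littlewood maximal function.

Fix an integer $n\geq2/\eta$ and put $\delta_{n+1}=1$. For $i=n,\ldots,1$ in turn, choose $s_{i}\in(0,\eta/8]$ so small that $\delta_{i}:=\leb(B(0,s_{i}))$ satisfies $\delta_{i}+Ms_{i}\leq\delta_{i+1}$. Let $\delta(\eta)=\delta_{1}$ and $K_{1}=K$. Given a compact set $K_{i}$ with $\leb(K_{i})<\delta_{i}$, take $h_{i}$ from Lemma~\ref{lemma:convex} for $K_{i}$ and $r=s_{i}$, and put
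\[
K_{i+1}:=K_{i}\cup\set{x\in\overline\Omega\colon L_{h_{i}}(x)\geq\eta/2}.
\]
Since $Dh_{i}$ is Lipschitz, $L_{h_{i}}$ is continuous and $K_{i+1}$ is compact. By \eqref{eq:weak}, $\leb(K_{i+1})<\delta_{i+1}$.

Let $h=\frac1n\sum_{i=1}^{n}h_{i}$. Only the bound on $L_{h}$ needs proof. If $x\in\Omega$ lies in exactly $m$ of the sets $K_{1},\ldots,K_{n}$, then $\tr Dh(x)\geq m/n$. At most $m+1$ indices $i\leq n$ have $x\in K_{i+1}$. For these $L_{h_{i}}(x)\leq1$, and for the others $L_{h_{i}}(x)<\eta/2$. Thus $L_{h}(x)\leq(m+1)/n+\eta/2\leq\tr Dh(x)+\eta$.
\end{proof}

\begin{proposition}\label{prop:null}
Every Lebesgue null set $E\subseteq\R^{d}$ is differentiably $(d-1)$-thin.
\end{proposition}
\begin{proof}
Fix an open ball $\Omega$ and $\eps\in(0,1)$. Let $\theta\colon\R\to[0,1]$ be smooth, with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. We choose mappings $h_{1},h_{2},\ldots$ recursively, using the notation
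\[
t_{j}:=\sum_{i<j,\ j-i\text{ even}}\tr Dh_{i},\qquad\theta_{j}:=\theta\circ t_{j},\qquad\eta_{j}:=\frac{2^{-j}\eps}{1+\sup_{\Omega}\abs{D\theta_{j}}}.
\]
The purpose of separating odd and even indices is that $\eta_{j+1}$ is known before $h_{j}$ is chosen.

Cover $E\cap\Omega$ by open balls $B_{1},B_{2},\ldots$ with $\sum_{n}\leb(B_{n})<\delta(\eta_{1})$, and let $n_{0}=0$. At step $j$ choose $n_{j}>n_{j-1}$ with $\sum_{n>n_{j}}\leb(B_{n})<\delta(\eta_{j+1})$. The compact set
\[
K_{j}:=\overline\Omega\cap\bigcup_{n_{j-1}<n\leq n_{j}}\overline{B_{n}}
\]
has measure less than $\delta(\eta_{j})$, by the preceding choice. Let $h_{j}$ be given by Lemma~\ref{lemma:max} for $K_{j}$ and $\eta_{j}$. On $\Omega$ put $h=c\sum_{j}\theta_{j}h_{j}$. Then $\abs{h}\leq\eps$.

Fix $x\in\Omega$ and restrict $j$ to one parity. We claim that $\sum\theta_{j}h_{j}$ can be differentiated term by term at $x$. If some $t_{j}(x)>2$, then all later terms vanish on one neighbourhood of $x$. Otherwise $\sum\tr Dh_{j}(x)\leq2$, and the claim follows by dominated convergence from
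\[
\abs{(\theta_{j}h_{j})(y)-(\theta_{j}h_{j})(x)}\leq(\tr Dh_{j}(x)+2^{-j}\eps)\abs{y-x},\qquad y\in\Omega.
\]
Adding the two parities, we find that $h$ is differentiable throughout $\Omega$ and that $\abs{Dh-Q}\leq\eps$, where $Q:=c\sum_{j}\theta_{j}Dh_{j}$.

The matrix $Q$ is symmetric and positive semidefinite. For each parity, the choice of $\theta$ gives
\[
\min\Bigl\{1,\sum\tr Dh_{j}\Bigr\}\leq\sum\theta_{j}\tr Dh_{j}\leq2+d.
\]
The upper bound shows that $\tr Q\leq1$, so $Q\in\Sy$ and $h$ is Lipschitz. The lower bound shows that $\tr Q\geq c$ on every $K_{j}\cap\Omega$. Hence $Q\in\Q_{d-1}$ on the open set $\Omega\cap\bigcup_{n}B_{n}$.
\end{proof}

\subsection{Sets with a tangent field.}\label{sec:tf}
This subsection is not needed for Theorem~\ref{thm:main}. Fix an open ball $\Omega$. Let $\K\subseteq\M$ be non-empty, compact, convex sets of $m\times d$ matrices, and let $g\colon\overline\Omega\to\R^{m}$ be Lipschitz with $Dg\in\M$ a.e. For $A\subseteq\Omega$, define $\cp(A)=\cp(A;g,\K,\M)$ as the infimum of those $\eps>0$ for which there are a Lipschitz mapping $h\colon\Omega\to\R^{m}$ and an open set $W$ with $A\subseteq W\subseteq\Omega$ such that
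\begin{equation}\label{eq:cap}
\abs{h-g}\leq\eps,\qquad Dh\in[\M]_{\eps}\text{ a.e.\ in }\Omega,\qquad Dh\in[\K]_{\eps}\text{ a.e.\ in }W.
\end{equation}
This set function is finite, monotone and outer regular. A set $E$ is $k$-thin precisely when $\cp(E\cap\Omega;0,\Q_{k},\Sy)=0$ for every $\Omega$.

\begin{lemma}\label{lemma:inner}
If $A\subseteq\Omega$ is $G_{\delta}$ and $\cp(K)=0$ for all compact $K\subseteq A$, then $\cp(A)=0$.
\end{lemma}
\begin{proof}
We first show that, for any subset $A'$ of an open set $U\subseteq\Omega$,
\begin{equation}\label{eq:exhaust}
\cp(A')=\sup\set{\cp(A'\cap K)\colon K\subseteq U\text{ compact}}.
\end{equation}
Let $\eps$ exceed the supremum. Take compact sets $F_{n}\subseteq U$ whose interiors increase to $U$, and mappings $h_{n}$ satisfying \eqref{eq:cap} for $A'\cap F_{n}$. Passing to a subsequence, we may assume that $h_{n}\to h_{0}$ uniformly. Let $(\varphi_{i})$ be a partition of unity on $U$ and let $\eta>0$. For each $i$ choose $n(i)$ so large that $\spt\varphi_{i}\subseteq F_{n(i)}$ and that $h_{n(i)}$ is as close to $h_{0}$ as Lemma~\ref{lemma:glue} requires. That lemma gives $\cp(A')\leq\eps+\eta$, which proves \eqref{eq:exhaust}.

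Now write $A=\bigcap_{j}U_{j}$ with $U_{j}\subseteq\Omega$ open, and suppose that $\cp(A)>\eps>0$. Repeated use of \eqref{eq:exhaust} gives compact sets $K_{j}\subseteq U_{j}$ with $\cp(A\cap K_{1}\cap\dots\cap K_{j})>\eps$ for all $j$. The set $K=\bigcap_{j}K_{j}$ is a compact subset of $A$, and each open neighbourhood of $K$ contains some $K_{1}\cap\dots\cap K_{j}$. So $\cp(K)\geq\eps$, a contradiction.
\end{proof}

We treat compact sets by duality with normal $1$-currents, in the spirit of~\cite{AM}. A \emph{flow} is a finite, compactly supported, $\R^{d}$-valued measure $T$ whose distributional divergence is a finite measure. Smirnov's theorem (\cite{S}; see also \cite[Corollary~3.3]{PSt}) provides, for each flow $T$, a measure $\nu$ on Lipschitz curves parametrised by arc length such that
\begin{equation}\label{eq:smirnov}
T=\int\gamma_{\#}(\gamma'\,dt)\,d\nu(\gamma),\qquad\abs{T}=\int\gamma_{\#}(dt)\,d\nu(\gamma).
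\end{equation}
In particular, $\nu$-almost every curve lies in $\spt T$ and satisfies $\gamma'=\frac{dT}{d\abs{T}}\circ\gamma$ almost everywhere.

\begin{lemma}\label{lemma:HB}
Let $K\subseteq\Omega$ be compact. Suppose that for all flows $T_{1},\ldots,T_{m}$ supported in $\overline\Omega$ there is a Borel mapping $F\colon\overline\Omega\to\M$, with rows $F_{i}$, such that $F(K)\subseteq\K$ and
\[
\sum_{i=1}^{m}\left(\int g_{i}\,d(\dv T_{i})+\int\skp{F_{i},dT_{i}}\right)\geq0.
\]
Then $\cp(K)=0$.
\end{lemma}
\begin{proof}
Suppose that $\cp(K)>\eps>0$. Consider the Banach space of continuous pairs $(u,F)\colon\overline\Omega\to\R^{m}\times\R^{m\times d}$. The pairs with $\abs{u-g}<\eps$ and $\dist(F,\M)<\eps$ on $\overline\Omega$, and with $\dist(F,\K)<\eps$ on $K$, form a non-empty, open, convex set. It misses the subspace of pairs $(h,Dh)$ with $h$ smooth on $\R^{d}$. By the Hahn--Banach Theorem, some functional
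\[
\Lambda(u,F)=\sum_{i=1}^{m}\left(\int u_{i}\,d\lambda_{i}+\int\skp{F_{i},dT_{i}}\right)
\]
vanishes on the subspace and is negative on the convex set. The first property says that $\dv T_{i}=\lambda_{i}$, so the $T_{i}$ are flows. The second gives $\Lambda(g,F)\leq-\eps\norm{\Lambda}<0$ for all continuous $F\colon\overline\Omega\to\M$ with $F(K)\subseteq\K$.

Any Borel $F$ with these constraints is a limit in $L^{1}(\sum\abs{T_{i}})$ of continuous ones. Indeed, approximate $F$ on $K$ by a continuous $F'\colon\overline\Omega\to\K$ and on $\overline\Omega$ by a continuous $F''\colon\overline\Omega\to\M$. Then take $\chi F'+(1-\chi)F''$, where the cut-off function $\chi$ equals $1$ on $K$ and is supported close to $K$. So $\Lambda(g,F)<0$ for Borel $F$ too, contrary to the hypothesis.
\end{proof}

A \emph{cone} will mean a set $C(e,\alpha)=\set{v\colon\skp{v,e}>(1-\alpha)\abs{v}}$ with $\abs{e}=1$ and $0<\alpha<1$. We call it \emph{basic} if $\alpha$ is rational and $e$ belongs to a fixed countable dense subset of the sphere. A Borel set $A$ is \emph{$C$-null} if every $\C^{1}$ curve has $\gamma'\notin C$ a.e.\ in $\gamma^{-1}(A)$. The following form of M\'ath\'e's result is proved in Appendix~\ref{app:hull}.

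\begin{lemma}\label{lemma:hull}
Let $C$ be a cone. Every $C$-null Borel subset of $\Omega$ is contained in a $C$-null $G_{\delta}$ subset of $\Omega$.
\end{lemma}

\begin{proposition}\label{prop:tf}
Let $0\leq k<d$. Every Borel set $E\subseteq\R^{d}$ with $\tdim E\leq k$ is $k$-thin.
\end{proposition}
\begin{proof}
Let $\tau$ be a tangent field of $E$ with $\dim\tau\leq k$. For each basic cone $C$, the Borel set $\set{x\in E\cap\Omega\colon\tau(x)\cap C=\emptyset}$ is $C$-null. Let $N_{C}\subseteq\Omega$ be a $C$-null $G_{\delta}$ set containing it. Call cones $C_{0},\ldots,C_{k}$ independent if every choice of vectors $v_{i}\in C_{i}$ is linearly independent. Put
\[
A:=\bigcap(N_{C_{0}}\cup\dots\cup N_{C_{k}}),
\]
where the intersection runs over all independent $(k+1)$-tuples of basic cones. Then $A$ is $G_{\delta}$. It contains $E\cap\Omega$, because $\tau(x)$ cannot meet $k+1$ independent cones.

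Let $K\subseteq A$ be compact and $T_{1},\ldots,T_{d}$ be flows supported in $\overline\Omega$. Put $\mu=\sum\abs{T_{i}}$ and $w_{i}=dT_{i}/d\mu$. By \eqref{eq:smirnov}, we have $w_{i}\notin C$ at $\mu$-almost every point of $N_{C}$, for every $i$ and every basic $C$. Any $k+1$ linearly independent vectors lie in some independent tuple of basic cones. Hence the span $V(x)$ of $w_{1}(x),\ldots,w_{d}(x)$ has dimension at most $k$ for $\mu$-almost every $x\in K$.

At these points let $F(x)=\pi_{V(x)^{\perp}}\in\Q_{k}$. Let $F=\Id$ on the rest of $K$ and $F=0$ outside $K$. Then $\skp{F_{i},w_{i}}=0$ holds $\mu$-a.e., and Lemma~\ref{lemma:HB} gives $\cp(K;0,\Q_{k},\Sy)=0$. By Lemma~\ref{lemma:inner}, the same is true of $A$, and hence of $E\cap\Omega$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}, \ref{thm:sharp} and~\ref{thm:drop}.}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
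Following Zahorski, we write $E$ as a countable union of pairwise disjoint $G_{\delta}$ sets $E_{n}$. This is possible for the following reason. If $E=\bigcup_{n}F_{n}$ with each $F_{n}$ a $G_{\delta}$ set, then $F_{n}\setminus\bigcup_{i<n}F_{i}$ is the intersection of a $G_{\delta}$ set with an $F_{\sigma}$ set. Every $F_{\sigma}$ set is in turn a countable disjoint union of differences of closed sets, and these are $G_{\delta}$.

By Proposition~\ref{prop:null}, the second part of Proposition~\ref{prop:main} applies to each $E_{n}$ with $k=d-1$. Let $f^{(n)}$ and $H_{n}\subseteq E_{n}$ be the resulting mapping and set, and put
\[
f=\sum_{n}2^{-n}f^{(n)},\qquad P=\bigcup_{n}H_{n}.
\]
The tangent fields of the disjoint sets $H_{n}$ combine to show that $\tdim P\leq d-l-1$. At any point $x$, all $f^{(n)}$ with $x\notin E_{n}$ are differentiable. Since they are uniformly Lipschitz, their contribution to $f$ is differentiable at $x$ as well. This proves (a). It also shows that, at a point of $E_{n}$, the mappings $f$ and $f^{(n)}$ have one-sided directional derivatives in the same directions. This proves (b).
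\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
The set $E$ is $k$-thin, by Proposition~\ref{prop:tf}. Proposition~\ref{prop:main} then gives $f$ and $H$ with $E\cap\Diff(f)\subseteq H$ and $\tdim H\leq k-l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By~\cite[Theorem~1.1]{PS}, some null set $E\subseteq\R^{d}$ contains a point of differentiability of every Lipschitz mapping $\R^{d}\to\R^{d-1}$. We may enlarge it to a null $G_{\delta}$ set. Let $f\colon\R^{d}\to\R^{l}$ be Lipschitz with $l<d$, and let $k=\tdim(E\cap\Diff(f))$. Then $k\geq0$.

Suppose that $k\leq d-l-2$. Theorem~\ref{thm:drop} provides a Lipschitz mapping $g\colon\R^{d}\to\R^{k+1}$ which is differentiable at no point of $E\cap\Diff(f)$. The pair $(f,g)$ has at most $d-1$ coordinates and is differentiable at no point of $E$. This is a contradiction.
\end{proof}

\appendix
\section{Appendix}
\subsection{Convex functions}\label{app:convex}
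\begin{proof}[Proof of Lemma~\ref{lemma:convex}]
Decreasing $r$ if necessary, choose a non-empty, bounded, open set $A\supseteq K$ with $\leb(A)=\leb(B)$, where $B=\overline{B(0,r)}$. Let $\mathcal V$ be the class of convex, $r$-Lipschitz functions $v\colon\R^{d}\to\R$ for which $\frac12\abs{x}^{2}-v(x)$ is convex. These functions have $1$-Lipschitz gradients, and $D^{2}v\in\Sy$ a.e. Their Legendre transforms $v^{*}$ are exactly the proper, lower semi-continuous functions $w$ such that $w=\infty$ outside $B$ and $w(p)-\frac12\abs{p}^{2}$ is convex; see~\cite[Proposition~12.60]{RW}.

The functional
\[
J(v):=\int_{A}v+\int_{B}v^{*}
\]
is finite for some $v\in\mathcal V$, and it is unchanged when a constant is added to $v$. We may thus normalise $v(0)=0$, which gives $v^{*}\geq0$. By the Arzel\`a--Ascoli Theorem and Fatou's Lemma, $J$ has a minimiser $v\in\mathcal V$. We claim that $D^{2}v$ has the eigenvalue $1$ almost everywhere in $A$. A fine mollification of the gradient of $v$ is then the required mapping $h$.

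Suppose instead that $v$ is twice differentiable at $x_{0}\in A$, with $Q:=D^{2}v(x_{0})<\Id$. Let $p_{0}$ be the gradient of $v$ at $x_{0}$, and put
\[
q(x):=v(x_{0})+\skp{p_{0},x-x_{0}}+\tfrac12\abs{x-x_{0}}^{2}.
\]
Then $q^{*}(p)=\skp{p,x_{0}}-v(x_{0})+\frac12\abs{p-p_{0}}^{2}$. For $t>0$, the function $\max\set{v^{*},q^{*}+t}$ is the Legendre transform of some $v_{t}\in\mathcal V$, and $v_{t}\leq\min\set{v,q-t}$. Write $b=\int_{\R^{d}}(1-\frac12\abs{y}^{2})^{+}\,dy$. The substitution $x=x_{0}+\sqrt t\,y$ and Fatou's Lemma give, as $t\to0$,
\begin{equation}\label{eq:gain}
\int_{A}(v-v_{t})\geq\int_{A}(v-q+t)^{+}\geq(1-o(1))\,b\,t^{1+d/2}\det(\Id-Q)^{-1/2}.
\end{equation}

Let $R=Q+\eta\Id$, where $\eta>0$ is so small that $R<\Id$. The function $\psi=v^{*}-q^{*}$ is convex and vanishes at $p_{0}$. Testing the supremum defining $v^{*}(p)$ at $x_{0}+R^{-1}(p-p_{0})$ shows that
\[
\psi(p)\geq\tfrac12\skp{(R^{-1}-\Id)(p-p_{0}),p-p_{0}}
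\]
in a neighbourhood of $p_{0}$. By convexity, $\set{\psi<t}$ lies in this neighbourhood for small $t$. For such $t$,
\begin{equation}\label{eq:loss}
\int_{B}(v_{t}^{*}-v^{*})=\int_{B}(t-\psi)^{+}\leq b\,t^{1+d/2}(\det R)^{1/2}\det(\Id-R)^{-1/2}.
\end{equation}
Since $\det Q<1$, we may choose first $\eta$ and then $t$ so small that \eqref{eq:gain} and \eqref{eq:loss} yield $J(v_{t})<J(v)$. This contradiction proves the claim.
\end{proof}

\subsection{$G_{\delta}$ hulls of cone null sets}\label{app:hull}
\begin{proof}[Proof of Lemma~\ref{lemma:hull}]
We use the set function of Section~\ref{sec:tf} with $m=1$. Put $p(v)=\min_{q\in\K}\skp{q,v}$. Say that $g$ is \emph{$\K$-steep} on a Borel set $A\subseteq\Omega$ if every $\C^{1}$ curve in $\Omega$ satisfies $(g\circ\gamma)'\geq p(\gamma')$ a.e.\ in $\gamma^{-1}(A)$. Weak$^{*}$ convergence of derivatives along curves gives the following fact.
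\begin{itemize}
\item[($*$)] If uniformly Lipschitz functions $h_{j}$ converge uniformly to $g$, and $Dh_{j}\in[\K]_{\eps_{j}}$ a.e.\ in open sets $W_{j}$ with $\eps_{j}\to0$, then $g$ is $\K$-steep on $\bigcap_{j}W_{j}$.
\end{itemize}
To a cone $C=C(e,\alpha)$ we associate the closed ball $\K_{C}$ with centre $e$ and radius $1-\alpha$, and the convex hull $\M_{C}$ of $\K_{C}\cup\set{0}$. For $\K=\K_{C}$ we have $C=\set{p>0}$. Thus a set is $C$-null if and only if the zero function is $\K_{C}$-steep on it.

\medskip\noindent\emph{Step 1: $\cp(A;g,\K,\M)=0$ if and only if $g$ is $\K$-steep on a $G_{\delta}$ set containing $A$.}

The forward implication follows from $(*)$. For the converse, by Lemma~\ref{lemma:inner} it suffices to consider a compact set $K$ on which $g$ is $\K$-steep. Reversing the orientation of curves gives $(g\circ\gamma)'\leq\max_{q\in\K}\skp{q,\gamma'}$ a.e.\ in $\gamma^{-1}(K)$. With $\M$ in place of $\K$, this inequality holds a.e.\ along every Lipschitz curve in $\overline\Omega$. Given a flow $T$ supported in $\overline\Omega$, choose a Borel mapping $F$ such that $F(x)$ maximises $\skp{q,\frac{dT}{d\abs{T}}(x)}$ over $q\in\K$ if $x\in K$, and over $q\in\M$ otherwise. By \eqref{eq:smirnov},
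\[
-\int g\,d(\dv T)=\iint(g\circ\gamma)'\,dt\,d\nu(\gamma)\leq\int\skp{F,dT}.
\]
Here the equality is clear for smooth $g$, and it extends to Lipschitz $g$ by mollification and dominated convergence. Lemma~\ref{lemma:HB} now applies.

\medskip\noindent\emph{Step 2: the lemma holds for $G_{\delta\sigma}$ sets.}

Let $A$ be the union of an increasing sequence of $C$-null $G_{\delta}$ sets $A_{j}\subseteq\Omega$. By Step~1, there are $h_{j}$ and $W_{j}\supseteq A_{j}$ satisfying \eqref{eq:cap} for $(0,\K_{C},\M_{C})$ and $\eps=2^{-j}$. Let $\gamma$ be a $\C^{1}$ curve in $\Omega$ of length $\ell$ with $\gamma'\in C$ everywhere, and put $b=\min p(\gamma')>0$. Then $(h_{j}\circ\gamma)'\geq b\,\mathbf 1_{W_{j}}(\gamma)-2^{-j}$ a.e., and so
\[
b\,\leb(\gamma^{-1}(W_{j}))\leq2^{-j}(2+\ell).
\]
For an arbitrary $\C^{1}$ curve, the set where $\gamma\in\Omega$ and $\gamma'\in C$ is a countable union of compact intervals. Hence the $G_{\delta}$ set $\bigcap_{n}\bigcup_{j\geq n}W_{j}\supseteq A$ is $C$-null.

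\medskip\noindent\emph{Step 3: if $g$ is $\K$-steep on a $G_{\delta\sigma}$ set $A$, then it is $\K$-steep on a $G_{\delta}$ set containing $A$.}

Consider the countably many pairs $(C,b)$ in which $C$ is a basic cone and $b$ is a rational number less than $\inf\set{p(v)\colon v\in C,\ \abs{v}=1}$. Let $Z_{C,b}$ be the set of $x\in\Omega$ for which there are points $y\in\Omega$ arbitrarily close to $x$ with
\[
y-x\in C\qquad\text{and}\qquad g(y)-g(x)>b\abs{y-x}.
\]
This set is $G_{\delta}$. The set $A\setminus Z_{C,b}$ is $G_{\delta\sigma}$, and it is $C$-null because $g$ is $\K$-steep on $A$. By Step~2, it lies in a $C$-null $G_{\delta}$ set $N_{C,b}$. Then $\widetilde A:=\bigcap_{(C,b)}(Z_{C,b}\cup N_{C,b})$ is a $G_{\delta}$ set containing $A$.

Let $\gamma$ be a $\C^{1}$ curve in $\Omega$. For almost every $t\in\gamma^{-1}(\widetilde A)$, the derivative $(g\circ\gamma)'(t)$ exists, and $\gamma(t)\in Z_{C,b}$ for all pairs with $\gamma'(t)\in C$. This derivative is the directional derivative of $g$ at $\gamma(t)$ in direction $\gamma'(t)$. So, for all these pairs,
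\[
(g\circ\gamma)'(t)\geq b-\lip(g)\diam\set{v\in C\colon\abs{v}=1}.
\]
Letting $C$ shrink and $b$ tend to $p(\gamma'(t))$ completes the step.

\medskip\noindent\emph{Step 4: capacitability.}

Fix a cone $C$ and let $\cp=\cp(\,\cdot\,;0,\K_{C},\M_{C})$. Let $A_{1}\subseteq A_{2}\subseteq\ldots$ be arbitrary subsets of $\Omega$, and let $s>\sup_{j}\cp(A_{j})$. Take $h_{j}$ and $W_{j}\supseteq A_{j}$ satisfying \eqref{eq:cap} with $\eps=s$. Passing to a subsequence, we may assume that $h_{j}\to g$ uniformly. Then $\abs{g}\leq s$ and $Dg\in[\M_{C}]_{s}$ a.e. By $(*)$, $g$ is $[\K_{C}]_{s}$-steep on the $G_{\delta\sigma}$ set $\bigcup_{n}\bigcap_{j\geq n}W_{j}$, which contains $\bigcup_{j}A_{j}$. Steps~3 and~1 give
\[
\cp\Bigl(\bigcup_{j}A_{j};g,[\K_{C}]_{s},[\M_{C}]_{s}\Bigr)=0,
\qquad\text{and hence}\qquad
\cp\Bigl(\bigcup_{j}A_{j}\Bigr)\leq s.
\]
So $\cp$ is continuous along increasing unions. Being also finite, monotone and outer regular, it is a Choquet capacity on $\Omega$. By Choquet's theorem~\cite[Theorem~30.13]{K}, the capacity of a Borel set is the supremum of the capacities of its compact subsets. For a $C$-null Borel set $A$ these all vanish, by Step~1. Thus $\cp(A)=0$, and Step~1 provides a $C$-null $G_{\delta}$ set containing $A$.
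\end{proof}

\end{document}
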